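# Entropy, periodic points and maximal measures of cohomologically hyperbolic rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational self-map of a complex projective manifold with a strictly largest dynamical degree $\lambda$. We prove that $f$ has topological entropy $\log\lambda$ and has $(1+o(1))\lambda^n$ isolated points of period $n$. When $f$ is defined over a number field, we prove Guedj's conjecture on the measure of maximal entropy, with uniqueness understood among adapted measures. Over $\mathbb C$ the conjecture is false: we construct such a map of $\mathbb P^4$ with no measure of maximal entropy.

## 1. Introduction

Let $X$ be a connected complex projective manifold of dimension $k$, and let $f:X\dashrightarrow X$ be a dominant rational map with dynamical degrees $\lambda_0,\dots,\lambda_k$. The map is *cohomologically hyperbolic* if $\lambda:=\lambda_p>\lambda_j$ for some $p$ and all $j\ne p$.

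Guedj [G2, G3] proposed a dichotomy. Maps that are not cohomologically hyperbolic should preserve a fibration or a foliation. Bedford, Cantat and Kim [BCK] disproved this half. The other half is the central conjecture of [G3].

**Conjecture (Guedj).** *A cohomologically hyperbolic map has an invariant probability measure $\mu$ that charges no hypersurface and has the following properties.*

1. *It is the unique measure of maximal entropy, and $h_\mu(f)=h_{\rm top}(f)=\log\lambda$.*
2. *It is mixing, and its Lyapunov exponents satisfy $\chi_p\ge\frac12\log(\lambda/\lambda_{p-1})$ and $\chi_{p+1}\le-\frac12\log(\lambda/\lambda_{p+1})$.*
3. *There are about $\lambda^n$ saddle points of period $n$, and they equidistribute to $\mu$.*

Invariant measures are probability measures giving no mass to the indeterminacy set $I(f)$. Such a measure is *adapted* if it integrates the logarithm of the distance to $I(f)\cup\operatorname{Crit}(f)$. Topological entropy is defined using the orbits that avoid $I(f)$. Let $P_n$ be the number of isolated fixed points of $f^n$ whose orbits avoid $I(f)$, counted with multiplicity.

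### Previous results

The conjecture is known for $p=k$ [G1, DS2, DNT1]. For $p<k$, the main results are the following.

* One always has $h_{\rm top}(f)\le\log\max_j\lambda_j$ [DS1]. Equality holds for holomorphic maps (Gromov and Yomdin), but can fail for rational maps that are not cohomologically hyperbolic [G2].
* The measure has been constructed for special classes, such as Hénon maps [BLS] and surface automorphisms [Ca], and for surface maps under an energy condition [BD, Du, DDG]. Jonsson and Reschke [JR] verified this condition for birational surface maps over number fields. In any dimension, De Thélin and Vigny [dTV] obtain a measure of maximal entropy assuming that certain integrals of $\log\operatorname{dist}(\cdot,I(f))$ converge.
* Periodic points are Zariski dense [Xi]. One has $P_n\le\lambda^{n+o(n)}$ [DNT2], and even $P_n=O(\lambda^n)$ ([LZ], using [Hu]). Li [Li] proved $P_n\sim\lambda^n$ for birational surface maps.
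* Luo and Zhou [LZ] deduce uniqueness among adapted measures, mixing and equidistribution from two hypotheses: an adapted measure of entropy $\log\lambda$ exists, and $P_n\le\lambda^n+o(\lambda^n)$. They verify the second for algebraically stable maps of surfaces and algebraically $p$-stable maps of $\mathbb P^k$.

As far as I know, $h_{\rm top}(f)=\log\lambda$ was open even for arbitrary birational maps of $\mathbb P^2$.

### New results

In Theorems A, B and C, $f$ is cohomologically hyperbolic. No stability, energy or invertibility assumption is made.

**Theorem A.** *One has $h_{\rm top}(f)=\log\lambda$. This number is the supremum of the entropies of the ergodic, adapted, hyperbolic measures.*

**Theorem B.** *One has $P_n=(1+o(1))\lambda^n$. The same holds when the points are counted without multiplicity.*

**Theorem C.** *Suppose that $X$ and $f$ are defined over $\overline{\mathbb Q}$. Then there is exactly one adapted invariant measure $\mu$ of entropy $\log\lambda$. It charges no hypersurface, its natural extension is Bernoulli, and it satisfies (2) and (3) of the conjecture.*

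**Theorem D.** *There is a cohomologically hyperbolic rational map of $\mathbb P^4_{\mathbb C}$ that has no measure of maximal entropy, on $\mathbb P^4$ or on any other smooth projective model.*

I do not prove that non-adapted measures of maximal entropy are impossible in Theorem C, and I do not treat non-projective Kähler manifolds. Since the case $p=k$ is known, **we assume $1\le p\le k-1$ and put $q=k-p$.**

### Results used

Besides standard facts and the height inequality stated in §7, we use the following.

* **Entropy bound** [DS1, G2]. Every invariant $\nu$ satisfies $h_\nu(f)\le h_{\rm top}(f)\le\log\max_j\lambda_j$.
* **Siu's inequality** [La, Theorem 2.2.15]. If $A,B$ are nef on an $r$-dimensional projective variety and $B^r>rB^{r-1}\cdot A$, then $B-A$ is big.
* **De Thélin** [dT]. An ergodic adapted measure of entropy $h>\log\max(\lambda_{p-1},\lambda_{p+1})$ has $\chi_p\ge\frac12(h-\log\lambda_{p-1})$ and $\chi_{p+1}\le-\frac12(h-\log\lambda_{p+1})$.
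* **Xie** [Xi, Theorem 7.1]. For a cohomologically hyperbolic map over an algebraically closed field, the periodic orbits contained in any given dense Zariski open set are Zariski dense.
* **Luo–Zhou** [LZ, Theorem 1.1]. Suppose that $P_n\le\lambda^n+o(\lambda^n)$. Then there is at most one adapted measure $\mu$ of entropy $\log\lambda$. If it exists, its natural extension is Bernoulli and $\lambda^{-n}\sum\delta_x\to\mu$. The sum may run over all isolated points of period $n$, with or without multiplicity, or over the saddle points with $p$ expanding directions.

Theorems A and D do not use the last two results.

The main tool is a weighted submultiplicativity inequality (§3). It regularizes the diagonal, as in [DS1], but records how close orbits come to the singularities. The use of Siu's inequality follows Dang [Da] and Xie [Xi]. The use of heights is inspired by [JR, MS, Li], and that of Liouville parameters by Favre [Fa].

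## 2. Notation and degree growth

Embed $X$ in a projective space so that the hyperplane section $Z=X\cap\{x_0=0\}$ contains $I(f)\cup\operatorname{Crit}(f)$. Let $\omega=dd^c\log|x|$ be the Fubini–Study form and $\rho(x,y)=|x\wedge y|/(|x||y|)$ the chordal distance. Put
$$D=1+\log\frac{|x|}{|x_0|},\qquad D_n=\sum_{j=0}^{n-1}D\circ f^j,$$
$$\omega_j=(f^j)^*\omega,\qquad \Omega_{a,b}=\sum_{j=a}^b\omega_j,\qquad \Omega_n=\Omega_{0,n}.$$
Thus $D\ge1$ and $dd^c(-D)\ge-\omega$. Unless stated otherwise, constants $C$ depend only on $X$, $f$ and the embedding.

Fix a finite atlas. By the Łojasiewicz inequality, the first two derivatives of $f$ and the inverse of its differential are bounded by $e^{CD}$. The chain rule gives a constant $C_0$ with the following properties.

**(F1)** On the ball $B(x,e^{-C_0D_N(x)})$, each $f^j$ with $j\le N$ is holomorphic with derivative at most $e^{C_0D_N(x)}$. On this ball each $\omega_j$, read in coordinates, varies by a factor at most $2$.

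**(F2)** $\rho(fx,fy)\le e^{C_0D(x)}\rho(x,y)$ for $x\notin Z$ and $y\notin I(f)$.

A *model* is a smooth projective modification. Integrals and intersection numbers are computed on a model where all the maps involved are morphisms. An *admissible form* is a smooth closed semipositive $(1,1)$-form on a model. A *weight* is the exponential of a quasi-plurisubharmonic function on a model. If $dd^c\log W\ge-\eta\Omega$, then $dd^cW\ge-\eta W\Omega$.

Write $\deg_j(f^n)=\omega^{k-j}\cdot\omega_n^j$ and $d_n=\deg_p(f^n)$. Fix $\theta\in(1/e,1)$ with $\theta\lambda>\lambda_j$ for all $j\neq p$.

**Lemma 2.1.** *Let $G_1,G_2:Y\dashrightarrow Y'$ be dominant maps of $r$-dimensional projective varieties, and let $1\le b\le r-1$. Fix finitely many big and nef classes on models of $Y'$, one of them called $H$. Put $\delta_i=(G_1^*H)^{r-i}\cdot(G_2^*H)^i$.*

*Let $\xi,\zeta$ be products of $r-b$ of these classes, and let $\xi',\zeta'$ be products of $b$ of them. Then $\langle\xi,\xi'\rangle:=G_1^*\xi\cdot G_2^*\xi'$ satisfies*
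$$\langle\xi,\xi'\rangle\asymp\delta_b,\qquad \frac{\langle\xi,\xi'\rangle\langle\zeta,\zeta'\rangle}{\langle\xi,\zeta'\rangle\langle\zeta,\xi'\rangle}=1+O\Big(\frac{\sqrt{\delta_{b-1}\delta_{b+1}}}{\delta_b}\Big),$$
*with constants independent of $G_1,G_2$.*

*Proof.* Each class lies between two positive multiples of $H$ in the pseudoeffective order. This gives the first claim.

Cross-ratios multiply. So we may assume that $G_1^*\xi$ and $G_1^*\zeta$ differ in a single factor, $A$ versus $A'$, and that $G_2^*\xi'$ and $G_2^*\zeta'$ differ in a single factor, $B$ versus $B'$. Intersecting with the other $r-2$ factors defines a bilinear form. By the Hodge index theorem, it has one positive eigenvalue.

Put $s=\delta_{b-1}$, $t=\delta_{b+1}$ and $\delta=\delta_b$, so that $st\le\delta^2$. Products among $A,A'$ are $\asymp s$, products among $B,B'$ are $\asymp t$, and mixed products are $\asymp\delta$. The class $h=\sqrt tA'+\sqrt sB'$ has $h^2\gtrsim\delta\sqrt{st}$, and the form
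$$Q(u,v)=(u\cdot h)(v\cdot h)/h^2-u\cdot v$$
is positive semidefinite. Take
$$u=A-\frac{A\cdot B'}{A'\cdot B'}A',\qquad v=B-\frac{A'\cdot B}{A'\cdot B'}B'.$$
Then $u\cdot B'=v\cdot A'=0$, so $u\cdot h=O(s\sqrt t)$ and $v\cdot h=O(t\sqrt s)$. Hence $Q(u,u)=O(s)$ and $Q(v,v)=O(t)$. By Cauchy–Schwarz,
$$A\cdot B-\frac{(A\cdot B')(A'\cdot B)}{A'\cdot B'}=u\cdot v=O(\sqrt{st}).\qquad\square$$

Apply the lemma to $G_1=\mathrm{id}$ and $G_2=f^n$, with the products $\omega_0^q,\omega_1^q$ and $\omega_0^p,\omega_1^p$. It gives $d_{n+1}d_{n-1}/d_n^2=1+O(\theta^n)$. The second differences of $\log d_n$ are thus exponentially small, so
$$d_n/\lambda^n\longrightarrow c_f\in(0,\infty).\tag{2.1}$$
See [Hu] for related results on degree growth.

## 3. Cutting an orbit in two

**Lemma 3.1.** *Let $n\ge0$, $N\ge1$, $0\le l\le k$, $\eta\ge0$ and $\beta,\ell\ge1$. Let $\Omega\ge\omega_n$ and $\Theta\ge\omega$ be admissible forms. Let $W,b$ be weights with*
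$$dd^c\log W\ge-\eta\Omega,\qquad dd^c\log b\ge-\eta\Theta.$$
*Let $S$ and $R$ be products of $k-l$ and $l$ admissible forms, respectively. Assume that $b$ and the factors of $R$ vary by a factor at most $2$ on each ball $B(x,e^{-\beta-C_0D_N(x)})$. Then*
$$\int WS\wedge(f^n)^*\big(e^{-D_N/\ell}\,bR\big)\le C(1+\eta\beta+\eta\ell)^k\int WS\wedge\Omega^l\int bR\wedge\Theta^{k-l}.$$

*Proof.* For small $\delta>0$, define on $X\times X$
$$u=\tfrac12\log\frac{\rho(y,z)^2+\delta^2}{2},\qquad K=2\omega(y)+2\omega(z)+dd^cu.$$
The form $K$ is the sum of $\omega(y)+\omega(z)$ and the pullback of a Fubini–Study form by $[\,\delta^{-1}y\wedge z:y\otimes z\,]$.

Where $\rho\le\delta$, this map takes bounded values in a suitable affine chart. In local coordinates, its first group of components is $\delta^{-1}A(y,z)(y-z)$, where $A$ is a uniformly injective holomorphic matrix. The pullback is therefore at least $C^{-1}\delta^{-2}dd^c|y-z|^2-C(\omega(y)+\omega(z))$. Since also $K\ge\omega(y)+\omega(z)$, we get
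$$K\ge C^{-1}\delta^{-2}dd^c|y-z|^2\quad\text{on }\{\rho\le\delta\}.$$

Substitute $y=f^n(x)$. Fix $t>0$ and take $\delta=e^{-\beta-C_0t}$. Let $R_z$ be the constant-coefficient form equal to $R$ at $z$. Up to a positive constant,
$$S(x)\wedge R(z)\wedge(dd^c|y-z|^2)^k=\big(S\wedge(f^n)^*R_z\big)(x)\wedge dV(z).$$
Suppose that $D_N(y)\le t$. Then $b(z)R_z\ge2^{-k-1}b(y)R_y$ for $z\in B(y,\delta)$. Integrating over this ball gives
$$\int_{\{D_N\circ f^n\le t\}}WS\wedge(f^n)^*(bR)\le C\int_{X\times X}G\,S\wedge R\wedge K^k,\tag{3.1}$$
where $G=W(x)b(z)$.

Put $\Sigma=\Omega(x)+\Theta(z)$. We have $K\le2\Sigma+dd^cu$, $dd^cG\ge-\eta G\Sigma$ and $-C(\beta+t)\le u\le0$. So for any product $T$ of $2k-1$ admissible forms,
$$\int GT\wedge K\le2\int GT\wedge\Sigma+\int u\,dd^cG\wedge T\le\big(2+C\eta(\beta+t)\big)\int GT\wedge\Sigma.$$
Using this $k$ times bounds (3.1) by
$$C(1+\eta\beta+\eta t)^k\int WS\wedge\Omega^l\int bR\wedge\Theta^{k-l}.$$
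Now integrate in $t$ against $e^{-t/\ell}dt/\ell$. $\square$

Take $\eta=0$ and $W=b=1$, and let $\ell\to\infty$. For monomials $S,R$ in the $\omega_j$ we get $S\cdot(f^n)^*R\le C(S\cdot\omega_n^l)(R\cdot\omega^{k-l})$. By induction this recovers the known bound
$$\omega_{j_1}\cdots\omega_{j_k}\le C\prod_{i=0}^{k-1}\deg_{k-i}(f^{j_{i+1}-j_i})\qquad(0=j_0\le j_1\le\dots\le j_k).$$
With (2.1), it follows that for $j_k\le n$,
$$\omega_{j_1}\cdots\omega_{j_k}\le C\lambda^n\theta^{\,n-(j_{q+1}-j_q)}.\tag{3.2}$$
Summing over the indices gives
$$\Omega_n^k\asymp\lambda^n.\tag{3.3}$$

**Lemma 3.2.** *An ergodic invariant measure $\nu$ that charges a hypersurface has entropy less than $\log\lambda$.*

*Proof.* Let $Z'$ be a hypersurface section with $\nu(Z')>0$. Let $\Gamma\subset X^{2n+1}$ be the closure of the set of orbit segments. The orbits starting in $f^{-n}(Z')$ lie in $\Gamma\cap\{x_n\in Z'\}$. By (3.2), the volume of this variety is at most
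$$C\,\omega_n\cdot\Omega_{2n}^{k-1}\le Cn^k\theta^n\lambda^{2n}.$$
By Lelong's inequality, as in Gromov's argument (see [DS1]), at most $C_\varepsilon n^k\theta^n\lambda^{2n}$ of these orbits can be $\varepsilon$-separated.

The sets $f^{-n}(Z')$ have a fixed positive measure. Katok's upper bound for entropy by covering numbers [Ka, Theorem 1.1], whose proof does not use continuity, gives $h_\nu(f)\le\log\lambda+\frac12\log\theta$. $\square$

## 4. From volume to entropy

The next result is a version of Yomdin's theorem for rational maps. It needs only a bound on the average of $D$, whereas [dTV] assumes convergence. The reason is that the cost of a close approach to $Z$ in Lemma 3.1 is polynomial in $D$.

**Proposition 4.1.** *Let $A\ge1$ and $E_n=\{D_n\le An\}$. Suppose that*
$$h:=\limsup_{n\to\infty}\frac1n\log\int_{E_n}\Omega_n^k>0.$$
*Then there is an invariant measure $\mu$ with $\int D\,d\mu\le A$ and $h_\mu(f)\ge h$. In particular, $\mu$ is adapted.*

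*Proof.* Constants may depend on $A$. Let $\sigma_n$ be the normalized restriction of $\Omega_n^k$ to $E_n$. Pass to a subsequence realizing $h$ along which $\mu_n=\frac1n\sum_{j<n}f^j_*\sigma_n$ converges to some $\mu$. By lower semicontinuity, $\int D\,d\mu\le A$. So $\mu(Z)=0$, and $\mu$ is invariant.

Fix a large $N$ and put $r=e^{-C_1N^2}$, where $C_1$ is a large constant. Choose a finite partition $\mathcal P$ of $X$ into sets of diameter less than $r$ with $\mu$-null boundaries. Call a cell *shallow* if it contains a point $a$ with $D_N(a)\le N^2$, and *deep* otherwise.

**Weights for one cell.** For a deep cell $P$, put $b_P=1$ and $\Theta_P=\Omega_N$. Then $\int b_P\Theta_P^k\le e^{CN}$.

For a shallow cell, choose $a$ as above and put
$$b_P=\frac{r^2}{\rho(\cdot,a)^2+r^2},\qquad\omega_P=\omega+\tfrac12dd^c\log\big(\rho(\cdot,a)^2+r^2\big),\qquad\Theta_P=\Omega_N+2\omega_P.$$
The form $\omega_P$ is Kähler and cohomologous to $\omega$. We claim that
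$$\int b_P\Theta_P^k\le C.\tag{4.1}$$
Outside $B(a,\sqrt r)$ we have $b_P\le r$, so this region contributes at most $re^{CN}$. Inside the ball, (F1) gives $\Omega_N\le e^{CN^2}\omega$. Lelong's monotonicity gives $\int_{B(a,\sqrt r)}\omega^i\wedge\omega_P^{k-i}\le Cr^i$. The ball therefore contributes at most $C+re^{CN^2}$. This proves (4.1) when $C_1$ is large.

In both cases $b_P\ge\frac12$ on $P$, and $dd^c\log(b_Pe^{-D_N/\ell})\ge-\Theta_P$ for every $\ell\ge1$. The variation hypothesis of Lemma 3.1 holds for $b_P$ and $\Theta_P$ with $\beta=CN^2$.

**Volume of a cylinder.** Put $m=\lfloor n/N\rfloor$. Fix cells $P^0,\dots,P^{m-1}$ and positive integers $\ell_0,\dots,\ell_{m-1}$. Let $F$ be the set of $x\in E_n$ such that
$$f^{iN}x\in P^i\quad\text{and}\quad\lceil D_N(f^{iN}x)\rceil=\ell_i\qquad(0\le i<m).$$
If $F\neq\emptyset$, then $\sum\ell_i\le(A+1)n$, and at most $An/N^2$ of the cells are deep. Define
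$$W_i=\prod_{j<i}\big(b_{P^j}e^{-D_N/\ell_j}\big)\circ f^{jN},\qquad\Omega^{(i)}=\omega+\sum_{j<i}(f^{jN})^*\Theta_{P^j}.$$
Expand $(\Omega^{(i+1)})^k$ and apply Lemma 3.1 with $\eta=1$ to each term. This gives
$$\int W_{i+1}(\Omega^{(i+1)})^k\le C(N^2+\ell_i)^k\int W_i(\Omega^{(i)})^k\int b_{P^i}\Theta_{P^i}^k.$$
If $n>mN$, treat the last $n-mN$ steps as one more block, with $b=1$ and $\ell=An$. This costs a factor $C_Nn^k$.

On $F$ we have $W_m\ge(2e)^{-m}$. By the inequality of arithmetic and geometric means, $\prod(N^2+\ell_i)\le(CN^2)^m$. There are at most $(CN)^m$ possible sequences $(\ell_i)$. Hence every atom $Q$ of $\bigvee_{j<n}f^{-j}\mathcal P$ satisfies
$$\int_{Q\cap E_n}\Omega_n^k\le C_Nn^k\exp\Big(Cn\frac{\log N}N\Big).$$

**Conclusion.** We obtain
$$\frac1nH_{\sigma_n}\Big(\bigvee_{j<n}f^{-j}\mathcal P\Big)\ge h-C\frac{\log N}N-o(1).$$
For fixed $s$, Misiurewicz's subadditivity argument [Wa, proof of Theorem 8.6] bounds the left side by $\frac1sH_{\mu_n}(\bigvee_{j<s}f^{-j}\mathcal P)+o(1)$. The atoms of this last partition have $\mu$-null boundaries. Letting $n$, then $s$, then $N$ tend to infinity gives $h_\mu(f)\ge h$. $\square$

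## 5. Proof of Theorem A

Fix $\Lambda\in(\theta\lambda,\lambda)$. For $0<\eta<1$ put
$$W_n=e^{-\eta D_n},\qquad V_n=\int W_n\Omega_n^k.$$
Then $dd^c\log W_n\ge-\eta\Omega_n$.

**Proposition 5.1.** *If $\eta$ is small enough, then $\sum_n\Lambda^{-n}V_n=\infty$.*

This implies Theorem A. Indeed, take $A\ge\max(1,\eta^{-1}\log\lambda)$. By (3.3), the set $\{D_n>An\}$ contributes $O(1)$ to $V_n$. So Proposition 4.1 gives an adapted measure of entropy at least $\log\Lambda$. Take ergodic components, let $\Lambda\to\lambda$, and apply the entropy bound and De Thélin's theorem.

We prove Proposition 5.1 through a linear inequality for the $V_n$ whose coefficients do not depend on $\eta$.

A *depth function* is a function $D'=-\frac1a\log\|s\|$, where $s$ is a homogeneous polynomial of degree $a$, nonzero on $X$, with $\|s\|=|s(x)|/|x|^a\le1$. Given $D'$ and $\kappa\in(0,1)$, put
$$T_n(M)=\int_{\{D'\circ f^{n-M}>\kappa/\eta\}}W_n\,\Omega_n^q\wedge\Omega_{n-M,n}^p.$$
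The first lemma says that little weighted volume comes close to a given hypersurface.

**Lemma 5.2.** *Given $D',\kappa,M$ and $\varepsilon>0$, there is an $L$ such that*
$$T_n(M)\le\varepsilon\Lambda^LV_{n-L}$$
*for all sufficiently small $\eta$ and all $n\ge L$.*

*Proof.* Constants may depend on $D',\kappa,M$, but not on $L>M$. Put $\tau=\kappa/\eta$ and
$$v=\frac1{2a}\log\frac{\|s\|^2+e^{-2a\tau}}2,\qquad\omega'=\omega+dd^cv\ge0,$$
$$b=\exp\big(-L(1+v/\tau)\big)\circ f^{L-M},\qquad\Theta=\omega+\frac L\kappa(f^{L-M})^*\omega'.$$
Then $dd^c\log b\ge-\eta\Theta$, and $b\ge1$ where $D'\circ f^{L-M}>\tau$. For fixed $L$ and small $\eta$ we have $b\le2$. Also $b\to e^{-L}$ almost everywhere as $\eta\to0$.

Since $|dv|\le Ce^{a\tau}$, the variation hypothesis of Lemma 3.1 holds with $\beta=a\tau+\log(CL)$. For small $\eta$ we have $\eta\beta\le a+1$.

Use $\Omega_n\le\Omega_{n-L}+(f^{n-L})^*\Omega_L$, and apply Lemma 3.1 at time $n-L$ with $N=L$ and $\ell=1/\eta$. We get
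$$T_n(M)\le CV_{n-L}\sum_{i=0}^q\int b\,\Omega_L^i\wedge\Omega_{L-M,L}^p\wedge\Theta^{q-i}.$$
Expand the powers of $\Theta$. By dominated convergence and (3.3), the terms without $\omega'$ total at most $Ce^{-L}\lambda^L$ for small $\eta$.

In the other terms, bound $b$ by $2$ and compute in cohomology. Every resulting monomial has at least $p+1$ indices that are $\ge L-M$, so $j_q\ge L-M$. By (3.2), these terms total at most $CL^{2k}(\theta\lambda)^L$.

Since $\lambda/e<\theta\lambda<\Lambda$, any large $L$ works. $\square$

The second lemma is Siu's inequality in the presence of weights.

**Lemma 5.3.** *Let $A$ and $B$ each be a nonempty sum of distinct forms among $\omega_0,\dots,\omega_M$. There are a depth function $D'$ and a constant $C_*$ such that $D_M\le C_*(1+D')$ and, for all $0<\eta\le\kappa<1$ and $n\ge M$,*
$$\int W_n\Omega_n^q\wedge(f^{n-M})^*A^p\le\Big((2k)^k\frac{A^p\cdot B^q}{B^k}+C_*\sqrt\kappa\Big)V_n+C_*T_n(M).$$

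*Proof.* Constants may depend on $A,B,M$. On a model $Y$, the form $A$ is the pullback of a Fubini–Study form by a generically finite morphism $\varphi$ to a projective space, obtained from a Segre embedding.

Fix $0\le i<p$. Let $\mathcal T$ be the space of $i$-tuples of hyperplanes, with its unitarily invariant probability measure. For $t\in\mathcal T$, let $Y_t$ be the preimage under $\varphi$ of their intersection. By Bertini's theorem, the general $Y_t$ is smooth and irreducible. Put
$$c_i=2(k-i)\frac{A^{i+1}\cdot B^{k-i-1}}{A^i\cdot B^{k-i}}.$$
By Siu's inequality, $c_iB-A$ is big on the generic fiber of $\mathcal Y=\{(y,t):y\in Y_t\}\to\mathcal T$. So some multiple $a(c_iB-A)$, twisted by an ample bundle from $\mathcal T$, has a nonzero section $\sigma$ on $\mathcal Y$. Use the natural metrics, and normalize so that $u=\frac1a\log\|\sigma\|\le0$.

On a general $Y_t$ we have $dd^cu+c_iB\ge A$. Put $\tau=\sqrt\kappa/\eta$ and $u_\tau=\max(u,-\tau)$. Then
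$$dd^cu_\tau+c_iB\ge\mathbf 1_{\{u>-\tau\}}A\quad\text{on }Y_t.\tag{5.1}$$

Let $\mathcal T_y$ be the fiber of $\mathcal Y$ over $y$, with its invariant probability measure. It is a product of projective spaces, on which $\sigma$ is a polynomial of fixed multidegree. Hence
$$\int_{\mathcal T_y}|u|\le C+\frac1a\Big|\log\max_{\mathcal T_y}\|\sigma\|\Big|.$$
The maximum vanishes only on a proper subvariety of $Y$. By the Łojasiewicz inequality, the right side is at most $C(1+D'(y))$ for a suitable depth function. Choose one $D'$ that works for all $i$ and also satisfies $D_M\le C(1+D')$. By Markov's inequality, the measure $\pi(y)$ of $\{u\le-\tau\}\cap\mathcal T_y$ satisfies
$$\pi(y)\le C\sqrt\kappa\quad\text{whenever }D'(y)\le\kappa/\eta.\tag{5.2}$$

Crofton's formula gives $\int[Y_t]\,dt=A^i$. At a point $y$, it expresses $A^i$ as an average over $\mathcal T_y$ of products of $i$ semipositive forms of rank at most one, each bounded by $CA$. Therefore
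$$\int\mathbf 1_{\{u\le-\tau\}}[Y_t]\,dt\le C\pi A^i.\tag{5.3}$$

Pull everything back by $f^{n-M}$, keeping the same letters. Put $J_i=\int W_n\Omega_n^q\wedge A^i\wedge B^{p-i}$. Wedge (5.1) with $W_n\Omega_n^q\wedge B^{p-i-1}$, integrate over $Y_t$, and average over $t$. Integration by parts bounds the term containing $dd^cu_\tau$ by $\eta\tau V_n=\sqrt\kappa V_n$. With (5.2) and (5.3), this gives
$$J_{i+1}\le c_iJ_i+C\sqrt\kappa\,V_n+CT_n(M).$$
Finally, $J_0\le V_n$ and $\prod_{i<p}c_i\le(2k)^kA^p\cdot B^q/B^k$. $\square$

*Proof of Proposition 5.1.* Put $v_n=\Lambda^{-n}V_n$. We choose the parameters in order.

**Choice of $L_1$.** Expand $\Omega_n^k\le(\Omega_{n-L_1}+\Omega_{n-L_1,n})^k$. Consider a term with $l<p$ factors $\Omega_{n-L_1,n}$. Lemma 3.1, with $b=1$, $\Theta=\omega$ and $\ell=1/\eta$, bounds its weighted integral by $CV_{n-L_1}\,\Omega_{L_1}^l\cdot\omega^{k-l}$. By (3.2), this is at most $CL_1^k(\theta\lambda)^{L_1}V_{n-L_1}$. So for a fixed large $L_1$,
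$$V_n\le\tfrac15\Lambda^{L_1}V_{n-L_1}+2^k\int W_n\Omega_n^q\wedge\Omega_{n-L_1,n}^p.\tag{5.4}$$

**Choice of $N$ and $M$.** Given $N$, choose $M$ with $\theta^{M-N-L_1}\le\lambda^{-N}$. Put
$$A=\Omega_{M-N-L_1,\,M-N},\qquad B=\omega_0+\omega_M.$$
By (3.2), $A^p\cdot\omega_0^q\le C_{L_1}\lambda^{M-N}$. Every other monomial of $A^p\cdot B^q$ has $j_q\ge M-N-L_1$, and so satisfies the same bound. Since $B^k\ge d_M$, we get $A^p\cdot B^q/B^k\le C_{L_1}\lambda^{-N}$. Fix $N$ so large that
$$2^{k+1}(2k)^k\frac{A^p\cdot B^q}{B^k}\le\tfrac1{10}\Lambda^{-N}.$$

**Choice of $\kappa$.** Take $D'$ and $C_*$ from Lemma 5.3. Choose $\kappa$ with $e^{2C_*\kappa}\le2$ and $2^{k+1}C_*\sqrt\kappa\le\frac1{10}\Lambda^{-N}$. Let $\eta\le\kappa$.

On the set $\{D'\circ f^{n+N-M}\le\kappa/\eta\}$ we have $W_n\le2W_{n+N}$. Split the integral in (5.4) along this set, and apply Lemma 5.3 at time $n+N$. This gives
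$$V_n\le\tfrac15\Lambda^{L_1}V_{n-L_1}+\tfrac15\Lambda^{-N}V_{n+N}+2^kT_n(M-N)+2^{k+1}C_*T_{n+N}(M).$$

**Conclusion.** Apply Lemma 5.2 to the last two terms. We obtain $L_2,L_3,n_0$, independent of $\eta$, such that for all small $\eta$ and all $n\ge n_0$,
$$v_n\le\tfrac15\big(v_{n-L_1}+v_{n+N}+v_{n-L_2}+v_{n+N-L_3}\big).$$
If $\sum v_n<\infty$, summing this inequality yields
$$\sum_nv_n\le5\sum_{n<n_0}\Lambda^{-n}\,\Omega_n^k.$$
The right side does not depend on $\eta$. But for each $n$, $v_n\to\Lambda^{-n}\Omega_n^k\asymp(\lambda/\Lambda)^n$ as $\eta\to0$. So this bound fails for small $\eta$, and the series diverges. $\square$

## 6. The sharp upper bound for periodic points

**Proposition 6.1.** *One has $P_n\le\lambda^n+o(\lambda^n)$.*

*Proof.* On $X\times X$, with coordinates $(y,z)$, put $H=\omega(y)+\omega(z)$ and $\zeta=\omega(y)^p\omega(z)^q$. Let $E$ be the exceptional divisor of the blow-up of the diagonal. The class $H-E$ is nef, because the components of $y\wedge z$ generate the ideal of the diagonal. Put
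$$K_N=\big((f^N\times f^N)^*E\big)\cdot(H-E)^{k-1}.$$
This class is defined on a model $Y_N$. We choose $Y_N$ to be isomorphic to $X\times X$ over the set where $D_N(y),D_N(z)<\infty$ and $f^Ny\ne f^Nz$. For $n\geq1$, the map $\gamma_n(x)=(f^nx,x)$ then lifts to $Y_N$, since $f^{n+N}\neq f^N$.

**Step 1: $P_n\le\gamma_n^*K_N$.** Let $x$ be a point counted by $P_n$. Let $\mathfrak a$ be the local ideal at $x$ of the fixed-point scheme of $f^n$, and let $E_x$ be the part of $\gamma_n^*E$ over $x$. Then $E_x\cdot\gamma_n^*(H-E)^{k-1}$ is the Samuel multiplicity of $\mathfrak a$. Since $\mathfrak a$ has $k$ generators, this is the multiplicity of the fixed point.

As $f^N$ is holomorphic near $x$, the effective divisor $\gamma_n^*(f^N\times f^N)^*E$ dominates $E_x$. Its remaining part contributes nonnegatively, because $H-E$ is nef. This proves Step 1.

From now on let $n,m\to\infty$ with $|n-m|\le1$. Define dominant self-maps of $X\times X$ by
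$$G_1(x,x')=(f^mx',x),\qquad G_2(x,x')=(f^nx,x').$$
For products $\xi,\xi'$ of $k$ divisor classes on the models $Y_N$, put
$$[\xi,\xi']=\lambda^{-n-m}\,G_1^*\xi\cdot G_2^*\xi',\qquad a(\xi)=\lambda^{-n-m}\,\gamma_{n+m}^*\xi.$$
By (2.1), $[\zeta,\zeta]\to c_f^2$ and $a(\zeta)\to c_f$.

In the notation of Lemma 2.1, we have $\delta_k\asymp\lambda^{n+m}$ and $\delta_{k\pm1}=O(\theta^n\lambda^{n+m})$. Write each divisor class as a difference of ample classes. The lemma and multilinearity show that, for fixed $\xi,\xi'$, all the brackets are bounded and
$$[\xi,\xi'][\zeta,\zeta]=[\xi,\zeta][\zeta,\xi']+o(1).\tag{6.1}$$

**Step 2.** *Let $\xi$ be a product of $k$ nef classes on a fixed model $Y=Y_{N'}$. Then for each $N$,*
$$0\le[K_N,\xi]-a(\xi)\le C_\xi\theta^N+o(1),\tag{6.2}$$
*where $C_\xi$ does not depend on $N$.*

Work on a sufficiently high model of $X\times X$. Let $A_j$ be the divisor of the pullback of the diagonal ideal by $(f^{m+j}x',f^jx)$. Then $G_1^*K_N=A_N\cdot G_1^*(H-E)^{k-1}$. Let $A'$ be the divisor of the pullback of the diagonal ideal of $Y$ by $(G_2(x,x'),\gamma_{n+m}(x'))$. Let $Z_j$ be the pullback of $Z$ by $(x,x')\mapsto f^jx$.

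By (F2), $A_{j+1}\ge A_j-C_0Z_j$. The analogous Lipschitz bound for $X\times X\dashrightarrow Y$ gives $A'\ge A_n-G_2^*B$, for an effective divisor $B$ that depends only on $Y$. So $A''=\min(A_N,A')$ satisfies
$$0\le A_N-A''\le C_0\sum_{j=N}^{n-1}Z_j+G_2^*B.\tag{6.3}$$
We intersect these divisors with $G_1^*(H-E)^{k-1}\cdot G_2^*\xi$.

On the support of $A''$, the maps $G_2$ and $\gamma_{n+m}(x')$ to $Y$ agree. So the contribution of $A''$ equals $\gamma_{n+m}^*\xi$ times the degree of $A''\cdot G_1^*(H-E)^{k-1}$ on a general fiber $\{x'=\text{const}\}$.

On that fiber put $w=f^mx'$, and write $E_v$ for the divisor of the maximal ideal of a point $v\in X$. Then
$$G_1^*(H-E)=\omega-E_w,\qquad A''=\sum_{f^Nv=f^Nw}E_v.$$
The degree is therefore $1$, and $A''$ contributes exactly $\gamma_{n+m}^*\xi$.

The divisor $G_2^*B$ contributes $O(\delta_{k+1})$. The divisor $Z_j$ contributes at most
$$C_\xi\sum_{b=0}^{k-1}\deg_{b+1}(f^j)\deg_b(f^{n-j})\deg_b(f^m)\le C_\xi(\theta^j+\theta^m)\lambda^{n+m},$$
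where $\theta^j$ comes from $b=p$ and $\theta^m$ from $b\ne p$. Summing in (6.3) proves (6.2).

**Step 3.** Apply (6.1) to the pair $(K_N,\xi)$, and use (6.2) for both $\xi$ and $\zeta$. Letting $n\to\infty$ and then $N\to\infty$ gives
$$a(\xi)=c_f^{-1}[\zeta,\xi]+o(1).$$
By linearity this also holds for $\xi=K_{N'}$. Exchanging the roles of $G_1$ and $G_2$ in (6.2) gives $[\zeta,K_{N'}]=c_f+O(\theta^{N'})+o(1)$. By Step 1,
$$\limsup\lambda^{-n-m}P_{n+m}\le1+O(\theta^{N'}).$$
Let $N'\to\infty$. $\square$

## 7. Proofs of Theorems B and C

Let $K\subset\mathbb C$ be a finitely generated field over which $X$, $f$ and the embedding are defined. For Theorem C, take $K$ to be a number field.

If $K$ is a number field, let $\mathrm{ht}$ be the Weil height, and let $d\sigma$ be the uniform probability measure on the embeddings $\sigma:K\to\mathbb C$.

In general, choose a transcendence basis $t_1,\dots,t_r$ of $K$. Let $\mathrm{ht}$ be Moriwaki's height for the polarization induced by the canonical metric on $\mathbb P^r$. Then $d\sigma$ is the normalized lift of Haar measure to the embeddings with $|\sigma(t_i)|=1$ for all $i$.

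In both cases we use Euclidean norms at the archimedean places. The usual functorial and positivity properties of heights hold [Mo]. We need the following inequality.

**Fundamental inequality** ([Zh, Theorem 5.2]; for finitely generated fields see [Mo, §5] and [YZ, §5.3]). *Let $\Gamma$ be a geometrically integral $k$-dimensional subvariety of a projective space over $K$, not contained in $\{x_0=0\}$. If the points of height at most $T$ are Zariski dense in $\Gamma$, then*
$$\int d\sigma\int_{\Gamma_\sigma}\log\frac{|x|}{|x_0|}\,\omega^k\le(k+1)\,T\deg\Gamma.\tag{7.1}$$

The cited results bound the arithmetic self-intersection of $\overline{\mathcal O}(1)$ on $\Gamma$ by the right side. That self-intersection equals the left side plus the height of $\operatorname{div}(x_0)$, which is nonnegative.

**Proposition 7.1.** *For $d\sigma$-almost every $\sigma$, the conjugate map $f_\sigma$ has an adapted measure of entropy $\log\lambda$.*

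*Proof.* We first bound the heights of periodic points, as in [Xi, MS]. Put $B=\omega_0+\omega_{2N}$. By (3.2), $\omega_N\cdot B^{k-1}\le C\theta^NB^k$. By Siu's inequality, $B-3\omega_N$ is big for some $N$. So there is a dense Zariski open set $V$ such that
$$3\,\mathrm{ht}(f^Nx)\le\mathrm{ht}(x)+\mathrm{ht}(f^{2N}x)+C\qquad\big(x\in V(\overline K)\big).$$
On a periodic orbit contained in $V$, choose $x$ so that $f^Nx$ has maximal height. The inequality shows that the whole orbit has height at most $C$. By Xie's theorem, these orbits are Zariski dense.

Let $\Gamma_n$ be the closure of $\{(x,fx,\dots,f^nx)\}$ in the Segre embedding. Its Fubini–Study form is $\Omega_n$, and it has a Zariski dense set of points of height at most $C(n+1)$. Put
$$a_n(\sigma)=\frac{\int_{X_\sigma}D_n\,\Omega_n^k}{n\int_{X_\sigma}\Omega_n^k}.$$
By (7.1), $\int a_n\,d\sigma\le C$. By Fatou's lemma, $\liminf a_n(\sigma)<\infty$ for almost every $\sigma$.

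For such a $\sigma$, Markov's inequality gives an $A$ such that $\{D_n\le An\}$ carries at least half of $\Omega_n^k$ for infinitely many $n$. Apply (3.3), Proposition 4.1 and the entropy bound. $\square$

*Proof of Theorem C.* Every embedding of a number field has positive mass. So $f$ itself has an adapted measure $\mu$ of entropy $\log\lambda$. By Proposition 6.1, the theorem of Luo and Zhou applies. It gives uniqueness, the Bernoulli property and equidistribution. De Thélin's theorem gives the bounds on the exponents, and Lemma 3.2 shows that $\mu$ charges no hypersurface. $\square$

*Proof of Theorem B.* The same argument applies to some conjugate $f_\sigma$. Taking total masses in the equidistribution statement gives both counts for $f_\sigma$. These counts and the dynamical degrees do not depend on the embedding of $K$. $\square$

## 8. Proof of Theorem D

Let $P(t)=t^3-t$, $\epsilon=10^{-4}$ and $|c|\le2$. Define
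$$f_c(x,y,z,w)=\Big(y,\ \ 3+\frac{P(y)}{\epsilon(x-1)(z-c)},\ \ \frac{P(z)}{\epsilon y},\ \ \frac{w^2}y\Big).$$
Let $g_c$ be the map given by the first three coordinates. Orbits satisfy
$$P(y_n)=\epsilon(y_{n-1}-1)(z_n-c)(y_{n+1}-3),\qquad P(z_n)=\epsilon\,y_nz_{n+1},\tag{8.1}$$
and $w_n^2=y_nw_{n+1}$.

The system (8.1) is a horseshoe. We choose $c$ so that its typical orbits come too close to $y=0$ for the variable $w$ to be recurrent.

**Step 1: coding.** On the disc $|\xi|\le1/20$, the polynomial $P$ has three inverse branches $\varphi_s$, $s\in\{-1,0,1\}$. They satisfy $\varphi_s(0)=s$ and $|\varphi_s'|\le2$.

Given symbols $(s_n,t_n)_{n\in\mathbb Z}$, apply $\varphi_{s_n}$ and $\varphi_{t_n}$ to the right sides of (8.1). This defines a contraction of the space of sequences bounded by $2$, in the supremum norm. So the solutions of (8.1) bounded by $2$ correspond bijectively to the full shift on nine symbols. They satisfy $|y_n-s_n|\le1/10$ and $|z_n-t_n|\le1/10$.

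For an arbitrary solution, put $r_n=\max(|y_n|,|z_n|)$. If $r_n>2$, then (8.1) gives
$$\tfrac34r_n^3\le7.5\,\epsilon\max(r_{n-1},r_n,r_{n+1})^3.$$
So $r_{n-1}$ or $r_{n+1}$ is at least $10r_n$, and by induction $r_j\to\infty$ in one direction. By Poincaré recurrence, every stationary random solution is almost surely bounded by $2$.

**Step 2: dynamical degrees.** All transcendental $c$ are conjugate under $\operatorname{Aut}(\mathbb C)$, so they give the same dynamical degrees. To estimate these, take $c$ transcendental and close to $1/2$.

Then $z_n\ne c$ on all the coded solutions. So $P(y_n)=0$ forces $y_j=1$ for all $j<n$. This event is null for the uniform Bernoulli measure. That measure therefore defines a $g_c$-invariant measure of entropy $\log9$.

The topological degree of $g_c$ is $3$. By (8.1), the maximum of the degrees of the coordinates along a general line grows at most by a factor $5$ at each step, so $\lambda_1(g_c)\le5$. The entropy bound now gives $\lambda_2(g_c)\ge9$.

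The product formula [DN] reads $\lambda_j(f_c)=\max(\lambda_j(g_c),2\lambda_{j-1}(g_c))$. Hence, for every transcendental $c$, the map $f_c$ is cohomologically hyperbolic, with
$$\lambda=\lambda_3(f_c)=2\lambda_2(g_c)\ge18.$$

**Step 3: the parameter.** Choose integers $1\le m_1<m_2<\cdots$. Put $t_j^*=1$ if $j\in\{m_1,m_2,\dots\}$, and $t_j^*=0$ otherwise. Let $(c_j)_{j\ge0}$ be the unique solution bounded by $2$ of
$$c_j=\varphi_{t_j^*}(\epsilon c_{j+1}),$$
and put $c=c_0$. Then $\delta_i:=|c_{m_i+1}|\le2(2\epsilon)^{m_{i+1}-m_i-1}$. Let the $m_i$ grow so fast that
$$\delta_i\le\exp(-2^{n_i}),\qquad\text{where }n_i=i\,(m_i+1)\,9^{m_i+1}.$$
There are uncountably many such sequences, and they give distinct values of $c$. We fix one with $c$ transcendental.

Put $m=m_i$. Let $\mathbf w_i$ be the word of length $m+1$ given by
$$s_0=\dots=s_{m-1}=1,\qquad s_m=0,\qquad t_j=t_j^*\quad(0\le j\le m).$$
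We claim that *every coded solution showing $\mathbf w_i$ at times $0,\dots,m$ satisfies $|y_m|\le\delta_i$.*

Let $\Delta$ be the maximum of $|y_j-s_j|$ and $|z_j-c_j|$ over $0\le j\le m$. From (8.1) and $|\varphi_s'|\le2$ we get
$$\begin{aligned}
|y_0-1|&\le30\epsilon|z_0-c|\le30\epsilon\Delta,\\
|y_j-s_j|&\le40\epsilon|y_{j-1}-1|\le40\epsilon\Delta&&(1\le j\le m),\\
|z_j-c_j|&\le2\epsilon|y_jz_{j+1}-c_{j+1}|\le6\epsilon\Delta&&(0\le j<m),\\
|z_m-c_m|&\le2\epsilon|y_mz_{m+1}-c_{m+1}|\le4\epsilon\Delta+2\epsilon\delta_i.
\end{aligned}$$
So $\Delta\le40\epsilon\Delta+2\epsilon\delta_i$, which proves the claim.

**Step 4: no maximal measure.** Let $\nu$ be an ergodic $f_c$-invariant measure that charges no hypersurface. Its natural extension is a stationary process $(y_n,z_n,w_n)$ with $y_n,w_n\in\mathbb C^*$. By Step 1, $(y_n,z_n)$ is coded by a stationary process on nine symbols. We have
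$$\log|w_0|=2^{-n}\log|w_n|+\sum_{j<n}2^{-j-1}\log|y_j|.$$
Almost surely, $\log|w_n|$ is bounded along a subsequence, by recurrence. Since $|y_j|\le2$, it follows that
$$\log|w_0|=\sum_{j\ge0}2^{-j-1}\log|y_j|,\tag{8.2}$$
and this series converges almost surely.

Thus $|w_0|$ is determined by the symbols. The argument of $w$ evolves by $2$-Lipschitz maps of the circle, so its relative entropy is at most $\log2$. By the Abramov–Rokhlin formula,
$$h_\nu(f_c)\le\log9+\log2.$$
Equality forces the symbols to be independent and uniformly distributed.

Suppose that they are. Then $\mathbf w_i$ occurs within the times $[0,n_i)$ with probability at least $1-e^{-i}$. By Borel–Cantelli and Step 3, almost surely, for every large $i$ there is a $j\in[m_i,n_i)$ with
$$2^{-j-1}\log|y_j|\le-1.$$
This contradicts the convergence of (8.2). Hence $h_\nu(f_c)<\log18\le\log\lambda$.

On any smooth projective model, the ergodic measures that charge a hypersurface also have entropy less than $\log\lambda$, by Lemma 3.2. By ergodic decomposition, no invariant measure has entropy $\log\lambda$. By Theorem A, $\log\lambda$ is both the topological entropy and the supremum of the entropies of invariant measures. So $f_c$ has no measure of maximal entropy. $\square$

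By Proposition 7.1, some conjugate of $f_c$ under $\operatorname{Aut}(\mathbb C)$ does have a measure of maximal entropy. Among cohomologically hyperbolic maps, the entropy is therefore invariant under field automorphisms, while the existence of a maximal measure is not.

## References

[BCK] E. Bedford, S. Cantat, K. Kim, *Pseudo-automorphisms with no invariant foliation*, arXiv:1309.3695.

[BD] E. Bedford, J. Diller, *Energy and invariant measures for birational surface maps*, Duke Math. J. 128 (2005).

[BLS] E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$. IV*, Invent. Math. 112 (1993).

[Ca] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).

[Da] N.-B. Dang, *Degrees of iterates of rational maps on normal projective varieties*, Proc. London Math. Soc. 121 (2020).

[dT] H. De Thélin, *Sur les exposants de Lyapounov des applications méromorphes*, Invent. Math. 172 (2008).

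[dTV] H. De Thélin, G. Vigny, *Entropy of meromorphic maps and dynamics of birational maps*, Mém. Soc. Math. Fr. 122 (2010).

[DDG] J. Diller, R. Dujardin, V. Guedj, *Dynamics of meromorphic maps with small topological degree III*, Ann. Sci. Éc. Norm. Supér. 43 (2010).

[DN] T.-C. Dinh, V.-A. Nguyên, *Comparison of dynamical degrees for semi-conjugate meromorphic maps*, Comment. Math. Helv. 86 (2011).

[DNT1] T.-C. Dinh, V.-A. Nguyên, T. T. Truong, *Equidistribution for meromorphic maps with dominant topological degree*, Indiana Univ. Math. J. 64 (2015).

[DNT2] T.-C. Dinh, V.-A. Nguyên, T. T. Truong, *Growth of the number of periodic points for meromorphic maps*, Bull. London Math. Soc. 49 (2017).

[DS1] T.-C. Dinh, N. Sibony, *Une borne supérieure pour l'entropie topologique d'une application rationnelle*, Ann. of Math. 161 (2005).

[DS2] T.-C. Dinh, N. Sibony, *Distribution des valeurs de transformations méromorphes et applications*, Comment. Math. Helv. 81 (2006).

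[Du] R. Dujardin, *Laminar currents and birational dynamics*, Duke Math. J. 131 (2006).

[Fa] C. Favre, *Points périodiques d'applications birationnelles de $\mathbb P^2$*, Ann. Inst. Fourier 48 (1998).

[G1] V. Guedj, *Ergodic properties of rational mappings with large topological degree*, Ann. of Math. 161 (2005).

[G2] V. Guedj, *Entropie topologique des applications méromorphes*, Ergodic Theory Dynam. Systems 25 (2005).

[G3] V. Guedj, *Propriétés ergodiques des applications rationnelles*, arXiv:math/0611302.

[Hu] F. Hu, *Degree growth of rational and meromorphic self-maps*, arXiv:2610.18094.

[JR] M. Jonsson, P. Reschke, *On the complex dynamics of birational surface maps defined over number fields*, J. Reine Angew. Math. 744 (2018).

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

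[Li] X. Li, *Counting periodic points of rational self-maps of projective varieties*, arXiv:2611.32875.

[LZ] M. Luo, Q. Zhou, *Measures of maximal entropy for meromorphic maps on compact Kähler manifolds*, arXiv:2610.28617.

[MS] Y. Matsuzawa, K. Sano, *On the height boundedness of periodic and preperiodic points of dominant rational self-maps on projective varieties*, arXiv:2603.09010.

[Mo] A. Moriwaki, *Arithmetic height functions over finitely generated fields*, Invent. Math. 140 (2000).

[Wa] P. Walters, *An Introduction to Ergodic Theory*, Springer, 1982.

[Xi] J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.

[YZ] X. Yuan, S.-W. Zhang, *Adelic line bundles on quasi-projective varieties*, arXiv:2105.13587.

[Zh] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).
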